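\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shX}{\mathcal{X}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\primid}{\mathfrak{p}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[Hurwitz spaces in small characteristic]
{Hurwitz spaces over arbitrary curves in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the coverings of a fixed curve of genus $h$ with degree $d$ and monodromy group $S_d$ form an irreducible family in every characteristic, provided that the branch divisor has degree at least $4d^6(2h+1)$. With a larger bound, one may also prescribe the ramification, tame or wild, above finitely many points.
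\end{abstract}

\maketitle

\section*{Introduction}

Let $Y$ be a smooth connected projective curve of genus $h$ in characteristic $p\geq 0$. Consider the Hurwitz space of simply branched coverings $X\ra Y$ of degree $d$, with monodromy group $S_d$ and branch divisor of degree $b>0$. For the complex projective line this space is irreducible, by the work of Clebsch and Hurwitz. Fulton \cite{Fulton} carried their theorem over to $p>d$, and left the small characteristics open. This paper deals with the general form of his problem: \emph{Is the Hurwitz space irreducible for every base curve and in every characteristic?}

Over the complex numbers the answer is yes, by a theorem of Gabai and Kazez \cite{GK}; compare \cite{Bujokas}. Graber, Harris and Starr \cite{GHS} gave a proof for $b\geq 2d$. Versions with special fibers are due to Kanev \cite{Kanev} and Kulikov \cite{Kulikov}, among others. These arguments are topological. Fulton's specialization method transfers them to $p>d$, but it breaks down when $p$ divides the order of $S_d$. Christ, He and Tyomkin \cite{CHT2} recently settled the case $Y=\PP^1$ for all $p$, using Severi varieties on toric surfaces. For $h\geq 2$ and $p\leq d$ we know of no earlier result valid for general $d$.

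Our main result answers the question for all $Y$, $d$ and $p$, as soon as
$$
b\geq 4d^6(2h+1).
$$
This includes $p=2$, where simple ramification is wild. We also prove irreducibility when the covering is prescribed in formal neighborhoods of any finite set of points, with arbitrary ramification there. Both statements require many branch points. Our bound is surely not optimal, and the question remains open for $h\geq 2$ and small $b$.

As in \cite{GHS}, one wants to find a nodal covering in each component. The obstacle is that a limit of separable maps can be inseparable. If $p$ divides $d$, the inseparable maps move in families of dimension $b+(d-d/p)(2h-2)$. For $h\geq 2$ this exceeds the dimension of the Hurwitz space, so counting parameters does not exclude them. We therefore allow inseparable limits, and measure their inseparability by the vanishing of a discriminant $t$. We construct a stable limit in which $t$ vanishes to bounded order, while the total thickness of the nodes grows with $b$. On some boundary divisor through this limit, a node must then be thicker than the order of $t$. Such a node can be closed up by a local deformation that keeps the map separable.

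The paper is organized as follows. Section 1 contains the deformation theory. In Section 2 we show that attaching enough nodes to a primitive covering leads to a distinguished component, that of the spectral curves. The stable limit is constructed in Section 3, and Section 4 derives a separable nodal covering from it. Section 5 contains the main theorem, and Section 6 an application to function fields over finite fields.

\section{Deformations of coverings}

Throughout, $k$ is an algebraically closed field of arbitrary characteristic, $Y$ is a smooth connected projective curve of genus $h$ over $k$, and $d\geq 2$. The letter $z$ denotes a local parameter at the point of $Y$ under consideration.

Let $T\subset Y$ be a finite set. For each $y\in T$ we fix a finite free $k[[z]]$-algebra $B_y$ of rank $d$ that is regular and generically \'etale. Let $\beta_y$ be the order of its discriminant. Since $B_y$ is a product of power series rings and $k$ is infinite, it is generated by a single element $\theta_y$. Choose a divisor $D=\sum_{y\in T}m_yy$ with $m_y>2\beta_y$, and put
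$$
\Xi=\coprod_{y\in T}\Spec(B_y/z^{m_y}B_y),\qquad c=2h+1+\deg(D).
$$
The classical case is $T=\emptyset$ and $D=0$.

By a \emph{covering} we mean a finite generically \'etale morphism $f:X\ra Y$ of degree $d$, together with a $D$-isomorphism $f^{-1}(D)\simeq\Xi$. Here $X$ is a curve with at most nodes, possibly disconnected. The covering is called \emph{smooth} if $X$ is smooth. Its \emph{branch degree} is the even number $b=\deg(\omega_X)-d(2h-2)$. The isomorphism over $D$ determines the local structure above $T$, even in families:

\begin{lemma}\label{constant}
Let $f:X\ra Y_\Lambda$ be a flat family of coverings over a $k$-algebra $\Lambda$, and let $y\in T$. Then the $z$-adic completion of $f_*\O_X$ is isomorphic to $B_y\otimes_{k[[z]]}\Lambda[[z]]$.
\end{lemma}

\begin{proof}
Let $P$ be the characteristic polynomial of $\theta_y$, so that $P'(\theta_y)$ divides $z^{\beta_y}$. Lift the class of $\theta_y$ modulo $z^{m_y}$ to an element $\psi$ of the completion. Then $P'(\psi)$ divides $z^{\beta_y}$, and $zP'(\psi)^2$ divides $P(\psi)$. Newton's method gives a root of $P$ congruent to $\psi$ modulo $z$. This root defines a surjective homomorphism between locally free algebras of rank $d$, which is therefore bijective.
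\end{proof}

\begin{proposition}\label{smooth}
The coverings of branch degree $b$ form a smooth Deligne--Mumford stack $\shH_b$ of finite type and pure dimension $b$.
\end{proposition}

\begin{proof}
The connected components of a covering are stable maps, and the isomorphisms over $D$ form an affine scheme of finite type. So $\shH_b$ is algebraic and of finite type by \cite{AO}.

A covering is flat and locally of complete intersection. By \cite{Schroeer}, Proposition 2.1 and its proof, its cotangent complex reduces to the skyscraper sheaf $\Omega=\Omega^1_{X/Y}$, and $\Ext^i(\Omega,\O_X)=0$ for $i=0,2$. Infinitesimal automorphisms, deformations and obstructions with fixed fiber over $D$ are governed by $\Ext^i(\Omega,\O_X(-f^*D))$ for $i=0,1,2$. The twist does not change these groups, because $\Omega$ has finite support. Finally, $\Omega$ is locally the cokernel of a square Jacobian matrix, whose determinant defines a section of $\omega_X\otimes f^*\omega_Y^{-1}$. Hence $\Ext^1$ has dimension $b$.
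\end{proof}

Connected and irreducible components of $\shH_b$ thus coincide, and we just speak of \emph{components}. We next need a way to alter a family at a single point, even when the closed fiber is inseparable. This is a form of formal patching, as in \cite{HS}.

Let $\kappa\supset k$ be algebraically closed, and let $(\Lambda,\maxid)$ be a complete local noetherian $\kappa$-algebra with residue field $\kappa$. Let $f:\shX\ra Y_\Lambda$ be a morphism from a proper flat family of nodal curves. Suppose that the closed point $q\in\shX$ is isolated in its fiber under $f$. Then $B=\O_{\shX,q}^\wedge$ is finite and free over $\Lambda[[z]]$. For such algebras we write $B^\circ=\varprojlim\,(B/\maxid^nB)[1/z]$.

\begin{lemma}\label{patching}
Let $B'$ be a finite free $\Lambda[[z]]$-algebra with $B'/\maxid B'=B/\maxid B$, and let $\iota:B'^\circ\ra B^\circ$ be a $\Lambda[[z]]$-isomorphism lifting the identity. Then there is a proper flat family $f':\shX'\ra Y_\Lambda$ with the same closed fiber, with $\O_{\shX',q}^\wedge=B'$, and whose $\maxid$-adic completion agrees with that of $f$ outside $q$. The construction commutes with base change to quotients of $\Lambda$.
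\end{lemma}

\begin{proof}
Choose an affine neighborhood of $q$ in the closed fiber on which $z$ is regular and vanishes only at $q$. Let $C_n$ be its coordinate ring in $\shX\otimes\Lambda/\maxid^n$, and let $B_n,B'_n$ be the reductions of $B,B'$. Define the ring $C'_n$ by the sequence
$$
0\ra C'_n\ra C_n[1/z]\times B'_n\ra B_n[1/z]\ra 0,
$$
where the difference map on the right uses $\iota$. For $n=1$ this map is surjective with kernel $C_1$. So it is surjective for all $n$. Its source and target are flat over $\Lambda/\maxid^n$. Hence $C'_n$ is a flat deformation of $C_1$, and its formation commutes with base change.

The maps $C'_n[1/z]\ra C_n[1/z]$ and $C'_n/z^j\ra B'_n/z^j$ are bijective, because this holds for $n=1$ and their targets are flat. We can therefore glue $\Spec(C'_n)$ to the complement of $q$, compatibly with the maps to $Y$. Ample invertible sheaves on a curve lift to all thickenings, so Grothendieck's Existence Theorem algebraizes the resulting formal scheme and its morphism to $Y$.
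\end{proof}

If $f(q)\notin T$, the Existence Theorem also gives $f'^{-1}(D)\simeq f^{-1}(D)$. If the closed fiber is a covering, then $B^\circ$ and $B'^\circ$ lift the same \'etale algebra, so $\iota$ exists for every choice of $B'$. In this case one may prescribe deformations point by point, as in \cite{Schroeer}, Section 3.

We say that a smooth covering is \emph{simple} if each fiber outside $T$ has at least $d-1$ points.

\begin{proposition}\label{general}
A general member of any component is smooth and simple.
\end{proposition}

\begin{proof}
Choose a dense open subset on which the numbers of nodes, of branch points, and of ramification points of index two are constant. Let $X$ be a member. These numbers do not change if we deform $X$ over $k[[\lambda]]$.

A node $x_1x_2=0$ could be removed by patching in $x_1x_2=\lambda$, so $X$ is smooth. If two ramification points lay in one fiber outside $T$, replacing $z$ by $z+\lambda$ at one of them would create a branch point. If a point outside $T$ with local parameter $x$ had index at least three, replacing $z$ by $z+\lambda x^2$ would create a point of index two.
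\end{proof}

\section{Attaching nodes}

A \emph{pair} $\alpha$ on a covering $f:X\ra Y$ consists of two distinct points at which $f$ is \'etale, with the same image in $Y-T$. Identifying them gives a covering $X[\alpha]$ whose branch degree is larger by two. The use of this operation together with double transitivity goes back to \cite{GHS}, Section 2.

\begin{lemma}\label{pairs}
Let $X$ and $X'$ belong to the same component, and let $\alpha$ be a pair on $X$. Then there is a pair $\alpha'$ on $X'$ such that $X[\alpha]$ and $X'[\alpha']$ belong to the same component. If $X$ is smooth with monodromy group $S_d$, the component of $X[\alpha]$ does not depend on $\alpha$.
\end{lemma}

\begin{proof}
The ordered pairs on $X$ form a curve that is \'etale over $Y$. It is finite above the open subset of $Y-T$ over which $f$ is \'etale. Moving $\alpha$ in a connected component of this curve does not change the component of $X[\alpha]$. If the monodromy group is $S_d$, the curve is connected, which proves the second assertion.

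For the first, we may assume that $X$ and $X'$ are fibers of a family over a smooth connected curve $S$. Choose $y\notin T$ over which both are \'etale, and shrink $S$ so that all members are \'etale over $y$. Move $\alpha$ into the fiber over $y$. It then extends to a family of pairs over a connected finite \'etale covering of $S$.
\end{proof}

A \emph{quotient} of a covering $X$ is a surjective $Y$-morphism $X\ra Y'$, where $Y'$ is a smooth, possibly disconnected curve that is finite over $Y$ and \'etale over $Y-T$. Quotients correspond to subalgebras of $f_*\O_X$ that are \'etale outside $T$ and normal above $T$. Any two are contained in a third, so there is a maximal quotient. We call $X$ \emph{primitive} if its maximal quotient is $Y$. Primitive coverings are connected. The quotients of $X[\alpha]$ are those quotients of $X$ that identify the two points of $\alpha$.

\begin{proposition}\label{primitive}
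If one member of a component is primitive, then all members are. In this case a general member has monodromy group $S_d$.
\end{proposition}

\begin{proof}
Let $X\ra Y\times S$ be a family of coverings over a smooth connected curve $S$, and fix $Y'$ as above. Let $V$ be obtained from $X\times_YY'$ by normalizing at the points above $T$. By Lemma \ref{constant}, the completion of $V$ along these points is a constant family. So $V\ra S$ is proper and flat with reduced fibers, and $V_s$ arises from $X_s$ by the same construction.

The $Y$-morphisms $X_s\ra Y'$ correspond to the open and closed subschemes of $V_s$ that have degree one over $X_s$. By Stein factorization, the connected components of the $V_s$ form a finite \'etale $S$-scheme, and so do those of the $X_s$. Hence the existence of a surjection $X_s\ra Y'$ over $Y$ does not depend on $s$.

Now let $X$ be smooth, simple and primitive, with monodromy group $G\subset S_d$. Call two letters equivalent if they are equal or their transposition lies in $G$. The group $G$ permutes the equivalence classes. The nontrivial inertia groups outside $T$ are generated by transpositions, so they fix each class. Thus the classes define a quotient of $X$. There is only one class, and $G=S_d$.
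\end{proof}

Let $H$ be a primitive component. By the two preceding results, the coverings $X[\alpha]$ with $X\in H$ all lie in one component $H^+$, which is again primitive. We call $H,H^+,H^{++},\ldots$ the \emph{successors} of $H$.

Let $L$ be an invertible sheaf of degree $\ell$ on $Y$. Each point $a=(a_j)$ of the affine space $A=\bigoplus_{j=1}^dH^0(Y,L^{\otimes j})$ gives a polynomial
$$
F_a=w^d+a_1w^{d-1}+\ldots+a_d,
$$
which defines a \emph{spectral curve} $X_a$ in the total space of $L$. Trivialize $L$ near $T$, and regard $\theta=(\theta_y)$ as a section of $L$ on $\Xi$. Consider those $a$ for which $F_a$ restricts on $D$ to the characteristic polynomial of $\theta$, and for which $X_a$ is nodal and generically \'etale over $Y$. They form an open subset of an affine space. If it is nonempty, the corresponding coverings lie in a single component $H_L$, of branch degree $d(d-1)\ell$.

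\begin{proposition}\label{spectral}
Let $H$ be a primitive component whose members have arithmetic genus $g$. If $d(\ell-\deg D)\geq 2g+3$, then $H_L$ is defined and is a successor of $H$.
\end{proposition}

\begin{proof}
Let $X\in H$ be smooth. The extensions $\varphi\in H^0(X,f^*L)$ of $\theta$ form a nonempty affine space under $H^0(X,f^*(L(-D)))$. By the assumption on $\ell$, one may prescribe $\varphi$ freely on any subscheme of length at most four above $Y-T$.

A general $\varphi$ therefore embeds each of the finitely many ramified fibers. It takes no value three times in an unramified fiber, and it does not have the same $1$-jet at two points of such a fiber. Indeed, either event imposes two conditions on $\varphi$, and the fiber depends on one parameter. So the spectral curve defined by the characteristic polynomial of $\varphi$ is obtained from $X$ by identifying finitely many pairs.
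\end{proof}

\section{Stable limits with many nodes}

In this section and the next, $H\subset\shH_b$ is a component whose members are connected of arithmetic genus $g$. Set
$$
\gamma=g-1+d\qquad\text{and}\qquad\sigma=d(c-1).
$$
Let $\shM$ be the stack of stable maps to $Y$ of genus $g$ and degree $d$. It is proper with finite diagonal \cite{AO}. Let $\overline{H}\subset\shM$ be the closure of the image of $H$. An automorphism of $\Xi$ over $D$ is determined by the image of $\theta$, so the fibers of $H\ra\overline{H}$ have dimension at most $d\deg(D)$. Since $b=2\gamma-2dh$, we obtain
\begin{equation}\label{dimension}
\dim(\overline{H})\geq 2\gamma-\sigma.
\end{equation}

Let $f:X\ra Y$ be a geometric point of $\shM$. Write $X_i$ for the normalizations of the irreducible components that are not contracted by $f$, with genera $g_i$ and degrees $d_i$ over $Y$. A \emph{cluster} is a connected component $\Gamma$ of a fiber of $f$ that is not a smooth point of $X$. It is either a single node, which we call \emph{horizontal}, or a union of contracted components.

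Let $n_\Gamma\geq 1$ be the number of points of $\coprod X_i$ mapping to $\Gamma$. Let $p_\Gamma$ be the arithmetic genus of $\Gamma$, taken to be zero for a node, and put $\delta_\Gamma=p_\Gamma+n_\Gamma-1$. Comparing Euler characteristics gives
\begin{equation}\label{genus}
g-1=\sum_i(g_i-1)+\sum_\Gamma\delta_\Gamma,
\qquad\text{whence}\qquad\sum_\Gamma\delta_\Gamma\leq\gamma.
\end{equation}
Stability implies that $\delta_\Gamma\geq 1$, and that the horizontal nodes are the only clusters with $\delta_\Gamma=1$ and $n_\Gamma\geq 2$. Let $\epsilon(f)$ be the degree of $\omega_X$ on the contracted components. It equals $\sum(2p_\Gamma-2+n_\Gamma)$, where the sum runs over the one-dimensional clusters.

\begin{lemma}\label{moduli}
A stable map $f$ with $r$ horizontal nodes is defined over a field of transcendence degree at most $2\gamma-r+\epsilon(f)/2$ over $k$.
\end{lemma}

\begin{proof}
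Each $X_i\ra Y$ is a power of the relative Frobenius followed by a separable map. The latter has branch degree at most $2g_i-2+2d_i$. By Proposition \ref{smooth} with $D=0$, the map $X_i\ra Y$ is defined over an algebraically closed field of at most this transcendence degree.

Each cluster requires one more parameter, namely its image in $Y$. The attaching points on the $X_i$ are algebraic over these data. A one-dimensional cluster is a stable pointed curve, and requires at most $3p_\Gamma-3+n_\Gamma$ further parameters. By (\ref{genus}), the total is at most $2\gamma-r+\sum(p_\Gamma-n_\Gamma)$, summed over the one-dimensional clusters. The last sum is at most $\epsilon(f)/2$.
\end{proof}

Now consider a stable map $f:\shX\ra Y_R$ over a strictly henselian local $\kappa$-algebra $R$ with algebraically closed residue field $\kappa\supset k$. Each node of the closed fiber $f_0$ has a local equation $x_1x_2=s$, and we call $s\in R$ its \emph{parameter}. If $f_0$ has no cluster above $y_*\in Y(\kappa)$, then $f^{-1}(y_*)$ is the spectrum of a free $R$-algebra of rank $d$. We call its discriminant $t\in R$ the \emph{discriminant at $y_*$}. Both $s$ and $t$ are defined up to units and commute with base change.

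\begin{proposition}\label{many}
Suppose $g\geq 2d^5c$. Then there is a stable map $f:\shX\ra Y_R$ over some $R=\kappa[[\pi]]$ whose generic fiber is a smooth member of $H$, with the following properties:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The closed fiber satisfies $\epsilon(f_0)\leq 4\sigma$.
\item There are horizontal nodes $q_1,\ldots,q_m$ above $Y-T$ with parameters $s_1,\ldots,s_m$, and a point $y_*$ with discriminant $t$, such that
$$
\ord(s_1\cdots s_m)>(3\sigma+1)\ord(t).
$$
\end{enumerate}
\end{proposition}

The construction pulls the roots of a characteristic polynomial apart. It is an analog of the floor decompositions of Brugall\'e and Mikhalkin \cite{BM}, which are also used in \cite{CHT1}. The additional point here is the bound on $t$.

\begin{proof}
\emph{Step 1: Choice of the valuation.}
Choose $L$ so that $N=d\ell$ satisfies $2g+1\leq N\leq 2g+d$. Let $Z\subset A$ be the closure of the set of characteristic polynomials of sections $\varphi\in H^0(X,f^*L)$, where $X\in H$ is smooth. Over a dense open substack of $\overline{H}$, these sections form a vector bundle of rank $N+1-g$. Since $f^*L$ is very ample, a general $\varphi$ has separable characteristic polynomial, and $(X,\varphi)$ is then recovered by normalizing the spectral curve. So $Z$ is irreducible, and (\ref{dimension}) gives
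$$
\dim(Z)\geq\gamma-\sigma+N+d.
$$

The variety $Z$ is invariant under the scaling $a_j\mapsto\rho^ja_j$. Let $\Delta$ be a coordinate of the discriminant map $A\ra H^0(Y,L^{\otimes d(d-1)})$ that is nonzero at some point $a^0\in Z(k)$. It has weight $d(d-1)$ for the scaling. Let $Z'\subset A\times\AA^1$ be the closure of the set of points $(u,\tau)$ such that $\tau\neq 0$ and the point with coordinates
$$
a_j=\tau^{j(j-1)}u_j
$$
lies on $Z$. This set is isomorphic to $Z\times(\AA^1-\{0\})$. We regard $\Delta=\Delta(a)$ as a function on the normalization $\tilde{Z}$ of $Z'$.

We claim that some prime divisor of $\tilde{Z}$ inside $\{\tau=0\}$ satisfies
\begin{equation}\label{disc}
v(\Delta)\leq d(d-1)^2,
\end{equation}
where $v$ is its valuation, normalized by $v(\tau)=1$. Otherwise the function $\Delta/\tau^{d(d-1)^2}$ is regular on $\tilde{Z}$ and vanishes wherever $\tau$ does. But the curve $u_j=\tau^{j(d-j)}a_j^0$ lies on $Z'$ and meets $\{\tau=0\}$. On this curve $a_j=\tau^{j(d-1)}a^0_j$, so our function is the nonzero constant $\Delta(a^0)$. An irreducible curve in $\tilde{Z}$ above it gives a contradiction.

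Extend the local ring of this prime divisor to a ring $R=\kappa[[\pi]]$ with $\kappa\supset k$ algebraically closed, and extend $v$. After a finite extension, $F_a$ is the characteristic polynomial of a section $\varphi$ on a smooth member of $H$ over the field of fractions, and this member extends to a stable map $f:\shX\ra Y_R$. The $u_j$ have coefficients in $R$. Their reductions $\bar{u}_j$ generate a field of transcendence degree $\dim(Z)$ over $k$, because $\tilde{Z}\ra Z'$ is finite.

The scheme $\shX$ is normal and $\varphi$ is integral over $Y_R$, so $\varphi$ extends to $\shX$. For general $y_*\in Y(\kappa)$, the discriminant of $F_a(y_*)$ has valuation at most $v(\Delta)$. It is a multiple of the discriminant $t$ at $y_*$. Hence
\begin{equation}\label{t}
v(t)\leq d(d-1)^2.
\end{equation}

\emph{Step 2: The Newton polygon.}
Along each irreducible component of the closed fiber, divide $\varphi$ by the highest possible power of $\pi$ and restrict. This gives a nonzero rational section of $f^*L$ on the normalized component, the \emph{leading term}. On $X_i$ we denote it by $\varphi_i$, and we let $\mu_i$ be the valuation of the power removed. At the generic point of the closed fiber of $Y_R$, the roots of $F_a$ have valuations $\mu_i$, with multiplicities $d_i$.

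The Newton polygon of $F_a$ lies on or above the convex polygon with vertices $(j,j(j-1))$. If $\bar{u}_j\neq 0$, it passes through the $j$-th vertex. Then $j$ roots have valuation at most $2j-2$, and the others have valuation at least $2j$. Put $I_j=\{i\mid\mu_i\leq 2j-2\}$. The product of the first $j$ roots is the dominant term of $\pm a_j$. So $\bar{u}_j$ is a constant multiple of the product of the norms of the $\varphi_i$ with $i\in I_j$, and
\begin{equation}\label{divisor}
\operatorname{div}(\bar{u}_j)=\sum_{i\in I_j}f_*\operatorname{div}(\varphi_i).
\end{equation}

A nonzero $\bar{u}_j$ is determined by its divisor and one scalar. Comparing transcendence degrees, we see that at least $\dim(Z)-d$ points of $Y(\kappa)$ are zeros of some nonzero $\bar{u}_j$. Remove from these points the specializations of the images of the $N$ zeros of $\varphi$ on the generic fiber. The remaining set $\Sigma$ has at least $\gamma-\sigma$ elements.

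\emph{Step 3: The nodes.}
Let $y\in\Sigma$. Near $f_0^{-1}(y)$, the divisor of $\varphi$ is supported on the closed fiber. So the leading terms have no zeros or poles at smooth points above $y$. At a node $x_1x_2=s$ above $y$, the section $\varphi$ is invertible on the corresponding annulus. Hence
\begin{equation}\label{monomial}
\varphi=\rho x_1^e\cdot(\text{unit})
\end{equation}
for some integer $e$ and some nonzero $\rho\in R[1/\pi]$. The leading terms on the two branches have orders $e$ and $-e$.

On a contracted component, the orders of the leading term add up to zero. It follows that the orders of the $\varphi_i$ at the $n_\Gamma$ attaching points of a cluster $\Gamma$ above $y$ add up to zero. By (\ref{divisor}), there must be a cluster above $y$ with $n_\Gamma\geq 2$.

Call $y\in\Sigma$ \emph{good} if the $\delta_\Gamma$ of the clusters above $y$ add up to one. By (\ref{genus}), there are at least $2|\Sigma|-\gamma\geq\gamma-2\sigma$ good points. The only cluster above a good point is a horizontal node. The $\delta_\Gamma$ of all other clusters add up to at most $2\sigma$. This gives $\epsilon(f_0)\leq 4\sigma$, which is (i).

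Let $q_1,\ldots,q_m$ be the nodes above the good points outside $T$. Then
$$
m\geq\gamma-2\sigma-|T|\geq g-3dc.
$$
For each $q_\nu$, choose a nonzero $\bar{u}_j$ vanishing at its image, say to order $e_\nu>0$. By (\ref{divisor}), exactly one branch of $q_\nu$ belongs to an $X_i$ with $i\in I_j$, and in particular $j<d$. If $x_1$ is the coordinate on this branch, then (\ref{monomial}) holds with $e=e_\nu$. The valuations of $\varphi$ along the two branches differ by $e_\nu v(s_\nu)$. Step 2 therefore gives $v(s_\nu)\geq 2/e_\nu$. Moreover, $\sum e_\nu\leq\sum_{j<d}j\ell=(d-1)N/2$. The Cauchy--Schwarz inequality yields
$$
v(s_1\cdots s_m)\geq\frac{4m^2}{(d-1)N}.
$$
Since $g\geq 2d^5c\geq 32dc$, we have $m\geq 29g/32$ and $N\leq 65g/32$. Thus
$$
\frac{4m^2}{N}>\frac{3g}{2}\geq 3d^5c\geq(3\sigma+1)\,d(d-1)^3.
$$
Together with (\ref{t}), this proves (ii).
\end{proof}

\section{Separable limits}

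The closed fiber in Proposition \ref{many} may be inseparable on every component. The next lemma shows that this does no harm if a single node is thick enough.

\begin{lemma}\label{thick}
Let $f:\shX\ra Y_R$ be a stable map over $R=\kappa[[\pi]]$ whose generic fiber is a smooth member of $H$, and let $t$ be its discriminant at some point $y_*$. Suppose that a horizontal node $q$ above $Y-T$ has parameter $s$ with $\ord(s)>\ord(t)$. Then $H$ contains a covering $X[\alpha]$ with $X$ smooth.
\end{lemma}

\begin{proof}
Let $\nu_i$ be the order of vanishing of $df$ along the component $X_i$. Above $y_*$, the complete local rings of $\shX$ have the form $R[[x]]$. The discriminant of $R[[x]]/(z)$ is the norm of $dz/dx$, up to a unit. Hence $\ord(t)\geq\sum d_i\nu_i$. If $\nu_i>0$, then $X_i\ra Y$ is inseparable and $d_i\geq 2$. So $\ord(s)>2\nu_i$ for all $i$. After adjoining a square root of $\pi$, we may write $s=\pi^M\lambda_0$ with $\lambda_0\in\pi R$ and $M>2\nu_i$ for all $i$.

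Now let $z$ be a local parameter at $f(q)$. In $R[[x_1,x_2]]/(x_1x_2-s)$ we can write $z=P(x_1)+Q(x_2)$ with power series $P,Q$ over $R$. Choose $\rho\in\kappa$ such that $\rho s$ differs from the linear coefficients of $P$ and $Q$. Put $\Lambda=R[[\lambda]]$, and let $B$ be the complete local ring of $\shX_\Lambda$ at $q$. We want to replace it by the finite free $\Lambda[[z]]$-algebra
\begin{gather*}
B'=\Lambda[[x_1,x_2]]/(x_1x_2-\pi^M\lambda),\\
z=P(x_1)+Q(x_2)+\rho\pi^M(\lambda-\lambda_0)(x_1+x_2).
\end{gather*}

Let $E=\varprojlim\,(\Lambda/\maxid^n)((x))$. Expansion along the two branches identifies both $B^\circ$ and $B'^\circ$ with $E\times E$. Consider the first factor, where $x=x_1$. Let $\zeta$ and $\tilde{\zeta}\in E$ be the images of $z$ coming from $B$ and $B'$. Their difference is divisible by $\pi^M(\lambda-\lambda_0)$. If this branch lies on $X_i$ and $\nu=\nu_i$, then $d\zeta/dx$ is $\pi^\nu$ times a unit. Hence $d\tilde{\zeta}/dx=\pi^\nu u$ for a unit $u\in E$.

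By Taylor expansion, the equation $\tilde{\zeta}(x+\pi^{\nu+1}\eta)=\zeta(x)$ is $\pi^{2\nu+1}$ times an equation
$$
u\eta+\pi\eta^2G(\pi^{\nu+1}\eta)=(\lambda-\lambda_0)\xi,
$$
where $\xi\in E$ and $G$ is a power series over $E$. Here we have used $M>2\nu$. Iteration gives a solution $\eta\in E$ that vanishes for $\lambda=\lambda_0$. The continuous automorphism $x\mapsto x+\pi^{\nu+1}\eta$ of $E$ lifts the identity and sends $\tilde{\zeta}$ to $\zeta$. Treating the second factor in the same way, we obtain an isomorphism $\iota$ as in Lemma \ref{patching}.

Let $f':\shX'\ra Y_\Lambda$ be the patched family. For $\lambda=\lambda_0$ it is the given family, and its fiber over $D$ does not depend on $\lambda$. For $\lambda=0$ the node $q$ has parameter zero, while all other nodes keep their nonzero parameters. So the generic fiber for $\lambda=0$ has exactly one node. By the choice of $\rho$, both branches are \'etale over $Y$ at this node. Every irreducible component passes through the node, since the curve is connected. Hence this fiber is a covering, of the form $X[\alpha]$ with $X$ smooth.

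The open subset of $\Spec\Lambda[1/\pi]$ over which $f'$ is a family of coverings is irreducible. It contains the points $\lambda=\lambda_0$ and $\lambda=0$. Thus $X[\alpha]$ belongs to $H$. Coverings of this form make up a constructible subset of $H$, so there is also one over $k$.
\end{proof}

\begin{proposition}\label{nodal}
If $g\geq 2d^5c$, then $H$ contains a covering $X[\alpha]$ with $X$ smooth.
\end{proposition}

\begin{proof}
Suppose not. Take the stable map over $R=\kappa[[\pi]]$ from Proposition \ref{many}. Enlarging the ground field, we may assume $k=\kappa$. By \cite{EHKV}, Theorem 2.7, an algebraic stack of finite type with quasifinite diagonal admits a finite surjection from a scheme. So there is a finite surjection $W\ra\overline{H}$ with $W$ a normal variety. After a finite extension of $R$, our stable map is induced by a morphism $\Spec(R)\ra W$.

Let $O$ be the strict henselization of $W$ at the image of the closed point. The parameters $s_1,\ldots,s_m$ and the discriminant $t$ come from elements of $O$, which we denote by the same letters. They are nonzero, because their images in $R$ are.

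Let $\primid\subset O$ be a prime of height one, with valuation $v_\primid$ and geometric fiber $f_\primid$. If $s_i\in\primid$, then $q_i$ generizes to a horizontal node of $f_\primid$ above $Y-T$. Apply Lemma \ref{thick} to a complete extension of $O_\primid$ over which the generic fiber lifts to $H$. By our assumption, we obtain
$$
v_\primid(s_i)\leq v_\primid(t)\qquad\text{for all } i.
$$

Let $r$ be the number of indices $i$ with $s_i\in\primid$. Contracted components specialize to contracted components, on which the dualizing sheaf has positive degree. So $\epsilon(f_\primid)\leq\epsilon(f_0)\leq 4\sigma$. Since $W\ra\overline{H}$ is finite, every field of definition of $f_\primid$ has transcendence degree at least $\dim(\overline{H})-1$. Now (\ref{dimension}) and Lemma \ref{moduli} give
$$
2\gamma-\sigma-1\leq 2\gamma-r+2\sigma,
$$
that is, $r\leq 3\sigma+1$.

Consequently $v_\primid(s_1\cdots s_m)\leq(3\sigma+1)v_\primid(t)$ for every $\primid$. As $O$ is a normal noetherian domain, $s_1\cdots s_m$ divides $t^{3\sigma+1}$ in $O$, and hence in $R$. This contradicts Proposition \ref{many} (ii).
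\end{proof}

\section{Irreducibility of Hurwitz spaces}

We can now state the irreducibility theorem. Recall that $c=2h+1+\deg(D)$, and that there is no assumption on the characteristic.

\begin{theorem}\label{main}
For every even integer $b\geq 4d^6c$, the stack $\shH_b$ has exactly one primitive component.
\end{theorem}

In terms of monodromy groups, this reads as follows.

\begin{corollary}\label{hurwitz}
Let $b\geq 4d^6c$ be even. The smooth coverings of $Y$ with monodromy group $S_d$, branch degree $b$ and local algebras $B_y$ above the points $y\in T$ form a nonempty irreducible family, in which the simple coverings are dense. In particular, the Hurwitz space of simply branched coverings with monodromy group $S_d$ is irreducible for even $b\geq 4d^6(2h+1)$.
\end{corollary}

\begin{proof}
Such a covering $X\ra Y$ has no intermediate curves other than $X$ and $Y$. It is ramified outside $T$, because $b>\sum\beta_y$. So it is primitive. By Propositions \ref{general} and \ref{primitive}, the simple coverings with group $S_d$ contain a dense open subset of the unique primitive component. Forgetting the isomorphism over $D$ preserves irreducibility.
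\end{proof}

For example, one may prescribe arbitrary tame ramification indices above $r$ given points, with $c=2h+1+(2d-1)r$. Without special fibers, we can also list the imprimitive components.

\begin{corollary}
Let $T=\emptyset$, and let $b\geq 4d^6(2h+1)$ be even. The components of $\shH_b$ with connected members correspond bijectively to the isomorphism classes of connected finite \'etale coverings $Y'\ra Y$ whose degree is a divisor $n<d$ of $d$.
\end{corollary}

\begin{proof}
By the proof of Proposition \ref{primitive}, the maximal quotient $Y'$ is constant on each component. Its degree $n$ is less than $d$ because $b>0$. The coverings with maximal quotient $Y'$ are the compositions of $Y'\ra Y$ with the primitive coverings of $Y'$ of degree $d/n$ and branch degree $b$. The genus $h'$ of $Y'$ satisfies $2h'+1\leq n(2h+1)$, so Theorem \ref{main} applies to $Y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
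We first claim that every component $H$, of any branch degree $b$, contains a covering $X[\alpha_1]\cdots[\alpha_r]$ such that $X$ is smooth and its connected components, of degrees $d_i$, have genera $g_i<2d_i^5c$.

We argue by induction on $b$. Take a smooth member of $H$. If all its connected components satisfy the bound, we are done. Otherwise, choose one that does not. Its degree is at least two, because $h<2c$. It is a covering with respect to suitable factors of the $B_y$ and the same divisor $D$. Applying Proposition \ref{nodal} to it, we find a member $X'[\alpha]\in H$ with $X'$ smooth of branch degree $b-2$. The induction hypothesis for the component of $X'$ and Lemma \ref{pairs} now give the claim.

Suppose next that $H$ is primitive and $b\geq 4d^6c$. Starting from $X$, attach the pairs one at a time in the following order. As long as the maximal quotient differs from $Y$, choose a pair that it does not identify. Such a pair exists among the remaining $\alpha_i$, since attaching all of them gives a primitive covering. Each step lowers the degree of the maximal quotient. After at most $d-1$ steps we reach a primitive covering, of arithmetic genus
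$$
g'\leq\sum g_i+d-1\leq 2d^5c+d-2.
$$
Let $H'$ be its component. Then $H$ is a successor of $H'$.

Fix an invertible sheaf $L$ of degree $\ell=(4d^4+2)c$, independently of $H$. Since $\deg(D)\leq c-1$, we have
$$
d(\ell-\deg D)\geq 4d^5c+2d\geq 2g'+3.
$$
By Proposition \ref{spectral}, the component $H_L$ is also a successor of $H'$. Its branch degree is $d(d-1)\ell\leq 4d^6c\leq b$. So $H$ is the successor of $H_L$ with branch degree $b$. This proves uniqueness.

For existence, choose a separable monic polynomial of degree $d$ over $k(Y)$ that is congruent modulo $z^{m_y}$ to the characteristic polynomial of $\theta_y$, for each $y\in T$. By the proof of Lemma \ref{constant}, the normalization of $Y$ in the corresponding algebra is a covering. Attaching suitable pairs makes it primitive, with branch degree at least $4d^6c$. The preceding argument then shows that $H_L$ is defined and primitive. Its successors provide a primitive component for every even $b\geq 4d^6c$.
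\end{proof}

\section{Counting extensions of function fields}

Geometric irreducibility controls the number of field extensions with given discriminant degree as the constant field grows. Our theorem gives the main term also at the primes $p\leq d$, where wild ramification occurs.

\begin{proposition}
Let $Y$ be a smooth projective geometrically connected curve of genus $h$ over $\FF_q$. Let $d\geq 3$, and let $b\geq 4d^6(2h+1)$ be even. Consider the separable extensions of $\FF_{q^n}(Y)$ of degree $d$ with geometric monodromy group $S_d$ and discriminant of degree $b$. As $n\ra\infty$, the number of their isomorphism classes is
$$
q^{nb}\bigl(1+O(q^{-n/2})\bigr).
$$
\end{proposition}

\begin{proof}
Take $T=\emptyset$. The smooth primitive coverings form a Deligne--Mumford stack of dimension $b$ over $\FF_q$, which is geometrically irreducible by Theorem \ref{main}. All extensions in question define points of this stack. The simple coverings form a dense open substack. Its members have monodromy group $S_d$, and thus no nontrivial automorphisms, so it is an algebraic space. The Lang--Weil estimate \cite{LW}, applied to a dense open subscheme, gives the stated number of points. The complement contributes $O(q^{n(b-1)})$.
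\end{proof}

\begin{thebibliography}{99}

\bibitem{AO}
D.~Abramovich, F.~Oort:
Stable maps and Hurwitz schemes in mixed characteristics.
In: Advances in algebraic geometry motivated by physics, Contemp.\ Math.\ 276 (2001), 89--100.

\bibitem{BM}
E.~Brugall\'e, G.~Mikhalkin:
Floor decompositions of tropical curves: the planar case.
Proceedings of G\"okova Geometry-Topology Conference 2008, 64--90.

\bibitem{Bujokas}
G.~Bujokas:
The Hurwitz space of covers of an elliptic curve $E$ and the Severi variety of curves in $E\times\PP^1$.
arXiv:1409.0927.

\bibitem{CHT1}
K.~Christ, X.~He, I.~Tyomkin:
On the Severi problem in arbitrary characteristic.
Publ.\ Math.\ IH\'ES 137 (2023), 1--45.

\bibitem{CHT2}
K.~Christ, X.~He, I.~Tyomkin:
The irreducibility of Hurwitz spaces and Severi varieties on toric surfaces.
Preprint.

\bibitem{EHKV}
D.~Edidin, B.~Hassett, A.~Kresch, A.~Vistoli:
Brauer groups and quotient stacks.
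Amer.\ J.\ Math.\ 123 (2001), 761--777.

\bibitem{Fulton}
W.~Fulton:
Hurwitz schemes and irreducibility of moduli of algebraic curves.
Ann.\ of Math.\ 90 (1969), 542--575.

\bibitem{GK}
D.~Gabai, W.~Kazez:
The classification of maps of surfaces.
Invent.\ Math.\ 90 (1987), 219--242.

\bibitem{GHS}
T.~Graber, J.~Harris, J.~Starr:
A note on Hurwitz schemes of covers of a positive genus curve.
arXiv:math/0205056.

\bibitem{HS}
D.~Harbater, K.~Stevenson:
Patching and thickening problems.
J.\ Algebra 212 (1999), 272--304.

\bibitem{Kanev}
V.~Kanev:
Irreducibility of Hurwitz spaces.
arXiv:math/0509154.

\bibitem{Kulikov}
Vik.~S.~Kulikov:
Factorization semigroups and irreducible components of Hurwitz space, I, II.
arXiv:1003.2953, arXiv:1011.3619.

\bibitem{LW}
S.~Lang, A.~Weil:
Number of points of varieties in finite fields.
Amer.\ J.\ Math.\ 76 (1954), 819--827.

\bibitem{Schroeer}
S.~Schr\"oer:
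Curves with only triple ramification.
Ann.\ Inst.\ Fourier 53 (2003), 2225--2242.

\end{thebibliography}

\end{document}
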